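# Finite-time blow-up for two-dimensional inhomogeneous incompressible viscous flow with variable viscosity and smooth force

Claude

*Autonomous unpublished manuscript*

**Abstract.** P.-L. Lions constructed global weak solutions of the inhomogeneous incompressible Navier–Stokes system with density-dependent viscosity, and left their regularity open even in dimension two. We give a negative answer for the system with a smooth force. For every smooth positive viscosity law whose contrast exceeds an absolute constant, we construct a smooth solution, starting from rest and without vacuum, whose density becomes discontinuous in finite time. The force is $C^\infty$ in space and time across the singular time, has compact support, and can be arbitrarily small in any given $C^m$ norm.

## 1. Introduction

We study the system

$$
\begin{cases}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad (t,x)\in\mathbb R^+\times\mathbb R^2,\\
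\rho(\partial_tu+u\cdot\nabla u)-\operatorname{div}(2\mu(\rho)Du)+\nabla p=f,\\
\operatorname{div}u=0,\qquad (\rho,u)|_{t=0}=(\rho_0,u_0).
\end{cases}\tag{1.1}
$$

Here $\rho>0$ is the density, $u$ the velocity, $Du$ its symmetric gradient, $p$ the pressure and $\mu>0$ the viscosity. The system models a mixture of incompressible fluids.

Three features suggest that (1.1) should be globally regular. The density, and hence the viscosity, keeps its initial bounds. The kinetic energy is controlled by the data and the force. Finally, in dimension two the energy is invariant under the scaling of the equations.

For constant $\mu$ this expectation is correct. Smooth solutions are global by Ladyzhenskaya and Solonnikov [15]. Liao and Zhang [17] proved that even a patch with two arbitrary positive densities keeps its $W^{k+2,p}$ boundary regularity. Danchin and Mucha [7] treated $C^{1,\alpha}$ patches surrounded by vacuum.

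For variable $\mu$, Lions [19] obtained global weak solutions, with an external force, and raised the question of their regularity and uniqueness. Desjardins [8] improved the regularity of the velocity when $\mu(\rho_0)$ is close to a constant. Global regularity is known under smallness conditions involving the variation of the viscosity or the initial velocity. We refer to Abidi and Zhang [1], Huang and Wang [14], Paicu and Zhang [21], Gancedo and García-Juárez [11], Liao and Zimmermann [18], and Fan, Lü and Wang [9]. The large-data theorem of [24] concerns a different viscous term, $\nabla^\perp(\mu\operatorname{curl}u)$. The general problem is recorded as open in [22].

The most basic form of the question is whether smooth data and a smooth force produce a global smooth solution. We show that they need not.

**Theorem 1.1.** *There is an absolute constant $K_0$ with the following property. Let $\rho_1,\rho_2>0$, and let $\mu$ be smooth and positive on the closed interval between them, with*
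$$\mu(\rho_2)\ge K_0\,\mu(\rho_1).$$
*Let $T,\varepsilon_0>0$ and $m_0\in\mathbb N$. There exist a density $\rho_0$ with values in this interval and a force $f$, with*
$$\rho_0-\rho_1\in C_c^\infty(B(0,\varepsilon_0)),\qquad f\in C_c^\infty\big((0,\infty)\times B(0,\varepsilon_0)\big),\qquad \|f\|_{C^{m_0}}\le\varepsilon_0,$$
*such that (1.1) with $u_0=0$ has a smooth solution on $[0,T)\times\mathbb R^2$ with the following properties.*

1. *The velocity and pressure are supported in $B(0,\varepsilon_0)$, and $u(t)\to0$ in $W^{1,q}$ as $t\to T$, for all $q<\infty$.*
2. *The density converges in $C^\infty_{\rm loc}(\mathbb R^2\setminus\{0\})$ to a function which takes both values $\rho_1$ and $\rho_2$ in every punctured neighbourhood of the origin.*
3. *For every $q>2$,*
$$\lim_{t\to T}\|\nabla\rho(t)\|_{L^q}=\infty,\qquad \int_0^T\|\nabla u\|_{L^\infty}\,dt=\infty .$$

*The function $f/\rho$, extended by zero for $t\ge T$, is smooth as well.*

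Strong solutions are unique by the usual energy estimate, so these data admit no global strong solution.

**Remark 1.1.** The solution is localized, so the theorem holds on the torus and in any planar domain. It applies to $\mu(\rho)=\rho^\alpha$ for every $\alpha\neq0$. Its last assertion covers the form $\rho f$ of the force used in [19]. We do not settle the unforced problem or the case of small viscosity contrast.

**Remark 1.2.** Blow-up with a smooth source was obtained for the porous media equation by Córdoba and Martínez-Zoroa [6] (see also [3]). For the three-dimensional Navier–Stokes equations it was obtained by OpenAI (see Lei and Ren [16]). For the inviscid counterpart of (1.1), see [25]. As in [6], we pass through infinitely many scales and leave a remainder which is flat at the singular time. The mechanism here is different, and it borrows four ideas.

- A rough coefficient can amplify gradients, as in Meyers' example [20].
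- Cyclic motions in Stokes flow have a net effect given by a curvature form. This is the principle of swimming at low Reynolds number [23, 2]; see also the Lagrangian controllability of [12].
- Flows between nearly touching bodies are described by lubrication test fields, as in [13].
- Layered coefficients are handled through tangential derivatives, as in Chemin's striated regularity [4, 17] and the theory of laminates [5].

## 2. Structure and main ideas of the proof

Eight very viscous fingers point toward the origin in a much less viscous fluid. They behave like rigid rods. A displacement of size $\ell$, imposed far away by a force of size roughly $\ell$, reaches the tips and produces a strain of order one at scale $\ell$.

If the rods are translated around a closed loop, each of them receives a net load from the surrounding fluid. The key point is that these loads are dense among all loads. Repeating loops therefore reshapes the fingers at will. We use this to reproduce the configuration at a smaller scale, while thinning the smooth transition layer between the two fluids at least as fast. The scales decrease geometrically and the durations of the steps only polynomially, so the force is flat at the final time.

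**Conventions.** Rescaling time, we assume $\mu(\rho_1)=1$ and put $K=\mu(\rho_2)$. We write $D_t=\partial_t+u\cdot\nabla$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. All densities are even and all vector fields are odd under $x\mapsto-x$. We fix a radial cutoff $\chi$, on $\mathbb R$ or $\mathbb R^2$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

Let $\omega_i=(\cos\frac{i\pi}4,\sin\frac{i\pi}4)$, $i\in\mathbb Z/8$. Fix smooth convex open sets $B_i^*$ with $B_{i+4}^*=-B_i^*$ such that:

- $B_i^*$ lies in the sector of half-aperture $5^\circ$ about $\omega_i$, stays away from $0$, and coincides with this sector outside a compact set;
- the part of $\partial B_i^*$ where the outer normal makes an angle at most $82^\circ$ with $-\omega_i$ is a circular arc;
- the radii of these arcs for $i=0,1,2,3$ are distinct and lie in $[0.99,1.01]$.

Put
$$\beta(y)=\tfrac12\tanh(y/8)+\tfrac12\tanh(6y),\qquad \varpi(y)=e^{-|y|/4},$$
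so that $\beta'\simeq\varpi$ and $\beta'(0)>2$. Let $\varphi_\sigma$ be the flow of $\beta$. Choose a smooth even $r>0$ with $\beta r'=r$ for $|y|\ge y_1$; then $r\simeq e^{|y|}$. Parametrize $\partial B_i^*$ clockwise by $X_i^*(y)$, so that for $|y|\geq y_1$ the point $X_i^*(y)$ lies on a straight side and $|X^*_i|=r$. The motion we wish to imitate is
$$X_\sigma^*=e^{-\sigma}X^*\circ\varphi_\sigma,\qquad 0\le\sigma\le\sigma_0\le1 .$$
It does not move the points with $|y|\ge y_1$. We write $\varphi=\varphi_{\sigma_0}$ and
$$[Y]_{s,a}=\|\chi(\cdot-a)\partial_y^sY\|_{H^{1/2}},\qquad [Y]_s=\sup_a[Y]_{s,a},\qquad \mathcal H^d=r^\gamma H^d(\mathbb R),$$
where $\gamma\in(0,1/8)$ is the absolute constant of Lemma 3.1.

**Definition 2.1.** Let $s$ be a large integer and $\delta>0$. The class $\mathcal K$ consists of the shapes $X=X_\sigma^*+rY$ with $\|Y\|_{L^\infty}\le5\delta$ and $[Y]_s\le5$. The class $\mathcal B$ consists of those with $\sigma=0$, $|Y|\le\delta(2-\varpi)$ and $[Y]_s\le1$.

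By interpolation, the uniformly local $H^s$ norm of $Y$ tends to zero with $\delta$. We write $o(1)$ for such quantities. The class $\mathcal K$ is compact for locally uniform convergence.

Let $B_i$ be the finger bounded by $X_i$. A *position* is a family $q=(q_i)$, with $q_{i+4}=-q_i$, for which the sets $\overline{B_i}+q_i$ are disjoint. Solve the Stokes system with viscosity $1$ outside these sets, with velocity $e_i$ on the $i$-th one. Let $\vartheta_X(q)[e]$ be the force which this fluid exerts on the fingers, per unit of $y$. Then $\vartheta_X$ is a one-form on the set of positions, with values in $\mathcal H^{s-1/2}$.

**Proposition 2.1.** *Let $s$ be large and then $\delta$ small. For every $X\in\mathcal K$, the integrals $\oint\vartheta_X$ over loops based at $q=0$ are dense in $\mathcal H^{s-1/2}$.*

Now give the fingers viscosity $K$. Fix bump functions $\phi_i$ of integral one, supported well inside $B_i^*$. Section 3 provides a two-phase Stokes flow of slow growth with
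$$\int\phi_i(x-q_i)\,u\,dx=e_i .\tag{2.1}$$
Let $\mathcal V_{X,q}[e]$ be its trace on the interfaces. Loops are parametrized by unit time intervals and are stationary near the endpoints. Let $\mathsf b$ be a smooth $1$-periodic function of mean one which vanishes near the integers.

**Proposition 2.2.** *There are $\sigma_0$ and $s$ such that, for every small $\delta$, there exist $K_0$ and a finite family of pairs (a loop $q$, a constant $c=(c_i)$) with the following property. Let $K\ge K_0$, $T_*=\lceil K\sigma_0\rceil$ and $X(0)\in\mathcal B$. On each interval $[j,j+1]\subset[0,T_*]$ one can select a pair, depending on $X(0)$ and $X(j)$, so that every solution of*
$$\partial_t(X+q)=\mathcal V_{X,q}[\dot q+K^{-1}\mathsf b\,c]+\mathcal E,\qquad \|\mathcal E\|_{\mathcal H^{s+1/2}}\le K^{-2},\tag{2.2}$$
*stays in $\mathcal K$, with $\sigma=\sigma_0t/T_*$ and with the distances between fingers bounded below. Moreover,*
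$$e^{\sigma_0}X(T_*)\circ\varphi^{-1}\in\mathcal B,\qquad |\partial_y^j(Y(T_*)-Y(0))|\le o(1)\varpi\quad(j\le5).\tag{2.3}$$

The next proposition replaces the interface by a smooth layer and restores the inertia.

**Proposition 2.3.** *There are a class $\mathcal S$ of smooth densities with values between $\rho_1$ and $\rho_2$, and constants $C$, $C_J$, $C_m'$, with the following properties.*

*Each member of $\mathcal S$ equals $\rho_2$ at $\lambda\omega_0$ and $\rho_1$ at $\lambda(\omega_0+\omega_1)$ for $\lambda\ge C$. One member satisfies $|\nabla^j\rho|\lesssim_j\langle x\rangle^{-j}$ for all $j$.*

*For $\rho(0)\in\mathcal S$, $J\ge1$, $R\ge1$ and $0<\varepsilon\le1/C_J$, there is a smooth solution on $[0,T_*]\times\mathbb R^2$ of*
$$D_t\rho=0,\qquad\operatorname{div}u=0,\qquad \varepsilon R^{-2}\chi(x/R)\rho D_tu-\operatorname{div}(2\mu(\rho)Du)+\nabla p=F.\tag{2.4}$$
*The fields $u,p,F$ vanish for $t$ near $0$ and $T_*$, and*
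$$\rho(T_*,e^{-\sigma_0}\cdot)\in\mathcal S,\qquad |u|+\langle x\rangle|\nabla u|\le C\langle x\rangle^{1/4}.\tag{2.5}$$

*Suppose that at some time $|\nabla^j\rho|\le2\mathfrak h^{-j}$ for $1\le j\le m$, where $0<\mathfrak h(x)\le\langle x\rangle/4$ and $|\nabla\mathfrak h|\le1/4$. Then at that time, for $j+l<m$,*
$$|D_t^lu|+\langle x\rangle\mathfrak h^j|\nabla^jD_t^l(\nabla u,p)|\le C_m'\langle x\rangle^{1/4},\qquad \mathfrak h^j|\nabla^jD_t^lF|\le C_m'\varepsilon^J.\tag{2.6}$$

We first deduce the theorem from this proposition.

**Proof of Theorem 1.1.** Let $\ell_n=e^{-n\sigma_0}$ and $t_n=T-T_*\sum_{j\ge n}j^{-2}$. Choose $\Lambda_n\uparrow\infty$ so slowly that, for large $n$, the sequence $R_n=\ell_n^{1/\Lambda_n}$ decreases, $2\le\Lambda_n\le\sqrt n$, and $C_{J_n}\le n$ with $J_n=\lceil\Lambda_n^2\rceil$.

Start from the distinguished member of $\mathcal S$ at a large index $n_0$. For each $n\ge n_0$, apply Proposition 2.3 in the variables $\hat x=x/\ell_n$, $\hat t=n^2(t-t_n)$, with
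$$R=R_n/\ell_n,\qquad J=J_n,\qquad \varepsilon=n^2R_n^2\le R_n .$$
By (2.5) the steps can be concatenated. On $[t_n,t_{n+1}]$ the resulting fields solve (1.1) in $\{|x|\le R_n\}$ with force $n^2\ell_n^{-1}F$, and $\varepsilon^J\le\ell_n^{\Lambda_n}$. During step $n$, a particle starting from $x$ moves by at most $C\ell_n\langle x/\ell_n\rangle^{1/4}$.

*Bounds for the density.* For a large constant $A$ put
$$S_n(x)=\sum_{j=0}^{n}\langle x/(A\ell_j)\rangle^{-1/4},\qquad \mathfrak h_n=h_0e^{-NS_n}.$$
We have $|\nabla S_n|\le C/(A\ell_n+|x|)$, and $S_n\simeq1+|\log(\ell_n+|x|)|$ for $|x|\le1$. Given $m$, we claim that for $N$ large and then $h_0$ small, both independent of $n_0$,
$$|\nabla^j\rho(t_n)|\le\mathfrak h_{n-1}^{-j},\qquad 1\le j\le m.\tag{2.7}$$
This holds for $n=n_0$.

During step $n$, define $\mathfrak h$ along the trajectory starting from $x_0$ by
$$\mathfrak h=\mathfrak h_{n-1}(x_0)\exp\big(-C''\hat t\,\langle x_0/\ell_n\rangle^{-3/4}\big).$$
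For $h_0$ small, $\mathfrak h/\ell_n$ is admissible in (2.6). The differentiated transport equation gives $|D_{\hat t}\nabla^j\rho|\le C(m)\langle\hat x\rangle^{-3/4}\mathfrak h^{-j}$. So $|\nabla^j\rho|\le\mathfrak h^{-j}$ persists if $C''=C''(m)$ is large.

The displacement changes $S_{n-1}$ by at most $CA^{-3/4}\langle x_0/(A\ell_n)\rangle^{-3/4}$. For $A$ large, this is less than half of the new term in $S_n$. Hence $\mathfrak h\ge\mathfrak h_n$ at the end of the step if $N$ is large, which proves (2.7). In particular, the quantities in (2.6) lose only fixed powers of $\ell_n+|x|$.

*Localization.* Write $u=\nabla^\perp\psi$ with $\psi(t,0)=0$. On step $n$, set
$$\tilde u=\nabla^\perp(\chi(x/R_n)\psi),\qquad \tilde p=\chi(x/R_n)p,$$
and set both to zero for $t\le t_{n_0}$. Let $\rho_0$ be the initial density, cut off to $\rho_1$ outside $B(0,2R_{n_0})$. Let $\tilde\rho$ be its transport by $\tilde u$, and define $f$ by (1.1).

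From step $j$ on, particles in the unit ball move by at most $C\ell_j^{3/4}\le R_j/2$. Hence $\tilde\rho=\rho$ in $\{|x|\le R_n/2\}$ during step $n$. The proof of (2.7) also applies to $\tilde\rho$, with a larger $N$. For every space-time derivative $\partial^\alpha$ we conclude, with $N_\alpha$ independent of $n$, that
$$|\partial^\alpha f|+|\partial^\alpha(f/\tilde\rho)|\le C_\alpha n^{N_\alpha}\begin{cases}\ell_n^{\Lambda_n-N_\alpha},&|x|\le R_n/2,\\ \ell_n^{3/4}R_n^{-N_\alpha},&R_n/2\le|x|\le2R_n,\end{cases}$$
and $f=0$ elsewhere. Both bounds tend to zero. Thus $f$ and $f/\tilde\rho$ extend smoothly by zero for $t\ge T$, and $f$ is as small as required when $n_0$ is large.

*Blow-up.* Assertion 1 follows from (2.5). Away from the origin, $\tilde\rho$ is eventually independent of time. For large fixed $\lambda$, the particles located at $\lambda\ell_n\omega_0$ and $\lambda\ell_n(\omega_0+\omega_1)$ at time $t_n$ carry the densities $\rho_2$ and $\rho_1$. Afterwards they move by at most $C\lambda^{1/4}\ell_n$. This proves assertion 2. Morrey's inequality gives the first part of assertion 3, and Gronwall's inequality gives the second. ∎

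Section 3 collects the elliptic estimates. Propositions 2.1, 2.2 and 2.3 are proved in Sections 4, 5 and 6.

## 3. Some preliminary estimates for Stokes systems

We freely use Korn's inequality, Bogovskii's operator, and local Sobolev and Schauder regularity for the Stokes system; see for instance [10].

### 3.1. Solutions of slow growth

Let $\|(u,p)\|_\gamma=\|\langle x\rangle^{-\gamma}(u/\langle x\rangle,\nabla u,p)\|_{L^2}$. We allow a body force $\mathsf f+\operatorname{div}\mathsf F$ and a divergence $\mathsf g$, with $\langle x\rangle^{-\gamma}(\langle x\rangle\mathsf f,\mathsf F,\mathsf g)\in L^2$.

**Lemma 3.1.** *For all $\gamma>0$ below an absolute constant, the following problems are well posed in this norm:*

- *the Dirichlet problem outside the fingers, or inside one finger;*
- *the traction problem inside one finger, with normalization (2.1).*

*For the first problem, with solenoidal fields and zero boundary values, the velocity is bounded by the norm of the forcing as a functional on such fields. The constant is independent of the gaps between fingers, as long as $q$ stays bounded.*

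**Proof.** Choose $R$ so that the domain outside $B(0,R)$ consists of sector-like ends. Put $\mathsf w=\max(1,|x|/R)^{-\gamma}$.

Without a weight, the Dirichlet problem is solved by the Lax–Milgram lemma. In each end we have Hardy's inequality. We also have a right inverse $\mathfrak B$ of the divergence, obtained by solving on dyadic pieces and sending the flux to infinity. It is bounded with the weights $|x|^{a}$, $|a|\le1/2$. Replace $u$ by $\mathsf wu-\mathfrak B(\nabla\mathsf w\cdot u)$, and treat test functions in the same way with $1/\mathsf w$. This changes the bilinear form by $O(\gamma)$, with a constant depending only on the ends. The form therefore remains invertible. The pressure and the general data are recovered through the divergence equation.

Without a weight, the traction problem is well posed modulo constants, by Korn's inequality on a Lipschitz epigraph. Let $\bar u(\lambda)$ be the mean of $u$ on the arc $|x|=\lambda$. Now replace $u$ by $\mathsf wu-\int_R^{|x|}\mathsf w'\bar u\,d\lambda$, whose gradient is
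$$\mathsf w\nabla u+(u-\bar u)\otimes\nabla\mathsf w .$$
By Poincaré's inequality on arcs, the form again changes by $O(\gamma)$. Test functions have a limit at infinity, which we take to be zero. Hardy's inequality then controls the lower-order terms. ∎

We fix such a $\gamma$. Let $\mathcal N_X$ send a load to the boundary velocity of a finger of viscosity $1$, normalized by (2.1) with $e=0$. By local regularity on dyadic pieces,
$$\mathcal N_X:\mathcal H^{s-1/2}\to\mathcal H^{s+1/2}$$
is bounded, and the exterior Dirichlet-to-traction map is bounded in the opposite direction. Pulling back to a fixed domain shows that both are smooth in $q$ and Lipschitz in $Y$ for the norm $\|Y\|_{L^\infty}+[Y]_s$.

The same bounds hold with $\gamma/2$ in place of $\gamma$. By compactness and uniqueness, $\vartheta_X(q)[e]$ and $\mathcal N_X\vartheta_X(q)[e]$ are therefore continuous on $\mathcal K$ with values in $\mathcal H^{s-2}$ and $\mathcal H^{s-1}$, respectively.

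For $K$ large, the two-phase problem is solved by alternating the exterior Dirichlet problem and the interior traction problem, since each round gains a factor $K^{-1}$. It is thus well posed, with general data and normalization (2.1). Moreover,
$$\mathcal V_{X,q}[e]=e+K^{-1}\mathcal N_X\vartheta_X(q)[e]+O(K^{-2})\quad\text{in }\mathcal H^{s+1/2}.\tag{3.1}$$
All of this is uniform for bounded $q$ and gaps bounded below.

### 3.2. Layered viscosities

Let $\Phi$ be a bi-Lipschitz map on a rectangle $Q$ with coordinates $(y,z)$. Suppose that the viscosity in these coordinates is a measurable function $m(z)$. With $v=u\circ\Phi$ and $U=(\nabla v,p\circ\Phi)$, the Stokes system becomes
$$\operatorname{div}\Sigma=\mathsf f,\qquad \Sigma=\mathbb A(m,\nabla\Phi)U+\mathsf F,\qquad \operatorname{cof}\nabla\Phi:\nabla v=\mathsf g,$$
where $\mathbb A$ is smooth. Let $G$ bound $m^{\pm1}$ and the bi-Lipschitz constant. The energy and pressure estimates for $\zeta(v,p)$, with $\zeta$ a cutoff, give
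$$\|\zeta U\|_{L^2}\le C(G)\|\zeta(\mathsf F,\mathsf g)\|_{L^2}+C(G,\zeta)\big(\|v\|_{L^2}+\|\mathsf f\|_{H^{-1}}+\|\Sigma\nabla\zeta\|_{H^{-1}}\big).\tag{3.2}$$
The same holds on a half-rectangle with a homogeneous Dirichlet or traction condition.

We call $\mathcal G=(\partial_yv,\Sigma e_z)$ the *good components*. The equations express $\partial_z\mathcal G$ through $\mathsf f$ and first $y$-derivatives of $U$ and $\Sigma$. Conversely, $U$ is an algebraic function of $\mathcal G$, $m$, $\nabla\Phi$ and the data. Put
$$|h|_{k,Q}=\|h\|_{L^\infty(Q)}+\sum_{j\le k}\|\partial_y^jh\|_{L^2(Q)}.$$
This is an algebra norm, by the Gagliardo–Nirenberg inequality in $y$.

**Lemma 3.2.** *Assume also that $|\partial_y^j\nabla\Phi|\le G$ for $j\le2$. Let $Q'\Subset Q$, $k\ge2$ and $\mathsf d=(\mathsf f,\mathsf F,\mathsf g)$. Then*
$$|U|_{k,Q'}\le C_k\Big(|\mathsf d|_{k,Q}+|\nabla\Phi|_{k,Q}\big(\|U\|_{L^2(Q)}+|\mathsf d|_{2,Q}\big)\Big).\tag{3.3}$$
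*If $\mathsf d=0$ and $|U|+|\partial_yU|\le A$, then*
$$\|\zeta\partial_y^kU\|_{L^2}\le C(G)A\|\zeta\partial_y^k\nabla\Phi\|_{L^2}+C_{k,\zeta}A|\nabla\Phi|_{k-1,Q},\tag{3.4}$$
*where $C(G)$ does not depend on $k$.*

**Proof.** Apply (3.2) to $\partial_y^j(v,p)$, using difference quotients. The cutoff terms are of order $j-1$. For $j\le2$ the coefficients of the commutators are bounded. Thus $\mathcal G$, $\partial_y\mathcal G$, $\partial_z\mathcal G$ and $\partial_y\partial_z\mathcal G$ are in $L^2_{\rm loc}$, so $\mathcal G$ and $U$ are locally bounded.

For larger $j$ we use
$$\|[\partial_y^j,\mathbb A]U\|_{L^2}\lesssim\|\partial_y\mathbb A\|_{L^\infty}|U|_{j-1}+|\mathbb A|_j\|U\|_{L^\infty},$$
and (3.3) follows by induction. For (3.4), isolate the term $(D\mathbb A\,\partial_y^k\nabla\Phi)U$ in the commutator. The other terms are bounded by $C_k(|U|_{k-1}+A|\nabla\Phi|_{k-1})$, and (3.3) applies. ∎

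## 4. Density of the loads produced by closed loops

This section proves Proposition 2.1.

The set of positions is connected. Indeed $B_i+\lambda\omega_i\subset B_i$ for $\lambda>0$, so all fingers can be retracted far along their axes, where they move freely. The closure of the set of loop integrals is an additive group. Repeating small loops shows that it contains the line spanned by each value of $d\vartheta_X$. By the Hahn–Banach theorem, it suffices to prove:

$$v\in(\mathcal H^{s-1/2})^*\ \text{ and }\ \langle d\vartheta_X,v\rangle\equiv0\quad\Longrightarrow\quad v=0.\tag{4.1}$$

On $\partial B_i$, let $\kappa_i$ be the curvature, let a prime denote the clockwise arclength derivative, and let $T_i,N_i$ be the tangential and outer normal components of $v$. For $\alpha_0\le80^\circ$, let $A_i(\alpha_0)$ be the arc where the normal makes an angle at most $\alpha_0$ with $-\omega_i$.

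### 4.1. Two fingers near contact

Take a point of $\partial B_i$, with parameter $\xi$ and normal $\nu$, and a point of $A_j(80^\circ)$ with the same normal. Place $-B_j$ so that these two points face each other at distance $g$. Let $d$ denote distance from the point of contact. The finger $-B_j$ leaves its tangent line at rate at least $c\min(d,d^2)$, whereas $B_i$ crosses its own by at most $o(1)\min(d,d^2)$. So there is no other near contact between them.

If $i=j$, the contact is at the origin. If $i\ne j$, we put it at $D(\omega_i-\omega_j)$ with $D$ large, which keeps the pair away from its mirror image. The remaining fingers are retracted. This defines positions $q(\xi,g)$.

Write $\vartheta_X=\vartheta_\xi d\xi+\vartheta_gdg$ on this family. For $\alpha$ supported in a short interval, put
$$\mathcal L_g^X\alpha=g^{1/2}\Big(\int\alpha\,[\vartheta_\xi(\xi,g)-\vartheta_\xi(\xi,4g)]\,d\xi-\int\!\!\int_g^{4g}\partial_\xi\alpha\,\vartheta_g\,dg'd\xi\Big).$$
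This is an integral of $d\vartheta_X$, so it is annihilated by any $v$ as in (4.1). Let $\zeta$ be a cutoff equal to one near the points of contact.

**Lemma 4.1.** *For every $C^4$ field $v$ supported near the points of contact,*
$$\Big|\langle\mathcal L^X_g\alpha,v\rangle-\int\alpha\,\mathsf c\,E_{ij}(v)\,d\xi\Big|\le Cg^{1/4}\|\alpha\|_{C^1}\|v\|_{C^4},\tag{4.2}$$
*where*
$$E_{ij}(v)=(\kappa_i+\kappa_j)(\kappa_iT_j+\kappa_jT_i)+(\kappa_i+2\kappa_j)N_i'+(\kappa_j+2\kappa_i)N_j'+c_{ij}(N_i+N_j).$$
*Here $\mathsf c$ is a nonvanishing smooth function of the curvatures and of $|\partial_yX_i|$. The coefficient $c_{ij}$ is linear in $(\kappa_i',\kappa_j')$, with coefficients smooth in the curvatures. Moreover,*
$$\|(1-\zeta)\mathcal L_g^X\alpha\|_{\mathcal H^{s-1/2}}\le Cg^{1/4}\|\alpha\|_{C^1}.\tag{4.3}$$
*The last estimate persists if $q(\xi,g)$ is computed from a shape which is $O(g^2)$-close to $X$ in $C^5$.*

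**Proof.** Near a contact, use coordinates $(x,x_2)$ in which the walls are $x_2=-h_1(x)$ and $x_2=g+h_2(x)$, with $h_l=\kappa_lx^2/2+O(x^3)$. Here the indices $1$ and $2$ refer to the lower and upper wall. Put $h=g+h_1+h_2$ and $\kappa=\kappa_1+\kappa_2$.

For boundary data $v$, let $u_l$ be the first component on wall $l$. Let $\psi_l$ be the boundary values of a stream function, with the convention $u=(\partial_2\psi,-\partial_1\psi)$. With $Z=(x_2+h_1)/h$, set
$$\psi=\psi_1+h\big(u_1Z+\tfrac12(u_2-u_1)Z^2\big)+Q\,(3Z^2-2Z^3),\qquad Q=\psi_2-\psi_1-\tfrac h2(u_1+u_2)-c,$$
where the constant $c$ is chosen so that $\int Qh^{-3}dx=0$. This gives a solenoidal extension $\hat v$ of the data. Both sides of the gap communicate with infinity, so $\hat v$ can be continued outside the gap with bounded norm. For compactly supported data we take it to be $O(|x|^{-1})$. We have
$$Q=Wx+\tfrac12Bx^2+O(g)+O(h^{3/2}),$$
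where the $O(g)$ term is constant and, at $x=0$,
$$W=\psi_2'-\psi_1',\qquad B=\psi_2''-\psi_1''-\tfrac\kappa2(u_1+u_2).$$
Direct differentiation gives
$$|\partial_2^2\psi|\lesssim|W|h^{-3/2}+h^{-1},\qquad|\partial_1\partial_2\psi|\lesssim|W|h^{-1}+h^{-1/2},\qquad|\partial_1^2\psi|\lesssim|W|h^{-1/2}+1.$$

Test against a solenoidal field $w$ which vanishes on the walls. Its flux through the gap is independent of $x$, and $\partial_2^3\psi=-12Qh^{-3}$. Hence $\int\partial_2^2\psi\,\partial_2w_1=0$ over the gap. The Stokes residual of $\hat v$ therefore has norm $O(1+|W|g^{-1/4})$.

By Lemma 3.1, the true solution differs from $\hat v$ by the same amount. The pressure away from the contacts is controlled from the ends. Local regularity now gives (4.3).

Next apply this both to $v$ and to a translation $e$, whose quantities carry an index $e$. The error in the bilinear form is bounded by the product of the two residuals. Each gap thus contributes to $-\langle\vartheta[e],v\rangle$ the amount
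$$\int\Big(\frac{(u_2-u_1)(u_2^e-u_1^e)}h+\frac{12\,QQ_e}{h^3}\Big)dx+O(g^{-1/4}+|W_e|g^{-1/2}).\tag{4.4}$$
We evaluate this by the substitution $x=(2g/\kappa)^{1/2}t$, using
$$\int\frac{dt}{1+t^2}=\pi,\qquad\int\frac{t^2\,dt}{(1+t^2)^3}=\frac\pi8,\qquad\int\frac{(t^2-1/3)^2}{(1+t^2)^3}\,dt=\frac\pi3.$$

If the upper wall slides with unit relative speed, then $W_e=0$ and $Q_e=\frac{\kappa_2-\kappa_1}4(x^2-\frac{2g}{3\kappa})+O(h^{3/2})$. In this case (4.4) equals
$$\pi\Big(\frac2{\kappa g}\Big)^{1/2}\Big(u_2-u_1+\frac{2B(\kappa_2-\kappa_1)}{\kappa^2}+c'W\Big)+O(g^{-1/4}),$$
with $c'$ linear in $h_1'''(0),h_2'''(0)$. If the gap opens with unit speed, then $Q_e=-x+O(g)$, and (4.4) equals
$$\partial_g\Big[\pi\Big(\frac2{\kappa g}\Big)^{1/2}\frac{6W}\kappa\Big]+O(g^{-1}).$$

During the sliding, the points of contact move along the walls with speeds $\kappa_2/\kappa$ and $-\kappa_1/\kappa$. So $\dot W=-(\kappa_2\psi_1''+\kappa_1\psi_2'')/\kappa$, and $\dot\kappa$ is linear in the third derivatives. After an integration by parts in $\xi$, the limit of $\langle\mathcal L_g^X\alpha,v\rangle$ is the integral of $\alpha$ against a nonzero multiple of
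$$u_2-u_1+\frac{2B(\kappa_2-\kappa_1)}{\kappa^2}-\frac{6\dot W}\kappa+c''W .$$
This expression equals
$$\frac2{\kappa^2}\Big(\kappa(\kappa_1u_2-\kappa_2u_1)+(\kappa_1+2\kappa_2)\psi_1''+(\kappa_2+2\kappa_1)\psi_2''\Big)+c''W .$$
Since $v$ is odd, we have $u_1=T_i$, $u_2=-T_j$, $\psi_1''=-N_i'$, $\psi_2''=-N_j'$ and $W=N_i+N_j$. This proves (4.2). ∎

These relations form an elliptic system. Indeed,
$$E_{ii}=4\kappa_i^2T_i+6\kappa_iN_i'+2c_{ii}N_i .$$
Eliminate the tangential components and put $P_i=N_i'/\kappa_i$. The principal part of $E_{ij}$ becomes
$$\tfrac12(\kappa_i-\kappa_j)\big((2\kappa_i+3\kappa_j)P_i-(2\kappa_j+3\kappa_i)P_j\big).$$
For three fingers with curvatures $a,b,c$, the three brackets have determinant $\pm6(a-b)(b-c)(c-a)$.

If $68^\circ\le\alpha_0\le80^\circ$, every normal direction of $A_i(\alpha_0)$ occurs on the arcs $A_j(\alpha_0)$ of three consecutive fingers, including $B_i$. Their curvatures are distinct. For such a triple we obtain the identity
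$$(\mathbf N',\mathbf T)=\mathsf M_1\mathbf N+\mathsf M_2\mathbf E(v),\qquad |\mathsf M_1|=o(1),\quad|\mathsf M_2|\le C.\tag{4.5}$$

Similarly, at any point of $\partial B_i$ there are two indices $j\ne i$, with distinct curvatures, whose arcs $A_j(68^\circ)$ contain the same normal. The function $\kappa_j\mapsto\kappa_j(\kappa_i+\kappa_j)/(\kappa_i+2\kappa_j)$ is strictly increasing. So if $v$ vanishes on these two arcs, the two operators $E_{ij}$ give
$$(N_i',T_i)=\mathsf M_1N_i+\mathsf M_2\mathbf E(v),\tag{4.6}$$
with locally bounded coefficients.

### 4.2. Regularity of an annihilator

The field $v$ in (4.1) is only a distribution, so (4.2) does not apply directly. Call a family of functions *$\lambda$-smooth* if its $C^m$ norms are $O_m(\lambda^m)$ for all $m$. Let $\tilde X$ be $X$ mollified at frequency $\lambda$ near the points of contact. Its derivatives of order at most $10$ are $\lambda$-smooth there. Compute the positions from $\tilde X$, take $g=\lambda^{-200}$, and let $\alpha$ be $\lambda$-smooth.

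**Lemma 4.2.** *There is an absolute constant $\mathsf a$ such that, for $s$ large,*
$$\|\zeta\mathcal L_g^{\tilde X}\alpha\|_{H^{m-1/2}}\le C_mg^{-\mathsf a}\lambda^{m+1}\quad(m\ge0),$$
$$\|\zeta(\mathcal L_g^X-\mathcal L_g^{\tilde X})\alpha\|_{H^{m-1/2}}\le Cg^{-\mathsf a}\lambda^{m+3-s}\quad(m\le s).$$
*These estimates hold on $\partial B_i$. They also hold on $\partial B_j$ if the point of $\partial B_i$ lies on $A_i(80^\circ)$.*

The proof is in the Appendix. Let $\tilde E_{ij}$ and $\tilde{\mathsf c}$ correspond to $\tilde X$. By (4.2), the $H^{-6}$ norm of $\zeta\mathcal L_g^{\tilde X}\alpha-\tilde E_{ij}^*(\tilde{\mathsf c}\alpha)$ is $O(g^{1/4}\lambda)$. Interpolating with the first estimate of Lemma 4.2, for $m$ large, bounds its $H^d$ norm by $Cg^{1/8}\lambda^{d+7}$.

Take $s\ge200\mathsf a+20$. Suppose that $v\in H^{-d}$ near the points of contact, with $0\le d\le s-1/2$. The second estimate of Lemma 4.2 and (4.3) then give
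$$|\langle\tilde E_{ij}(v),\alpha\rangle|\le C(\lambda^{d-10}+\lambda^{-1})\tag{4.7}$$
for every $\lambda$-smooth $\alpha$. This is valid on the arcs. It is valid at every point of $\partial B_i$ if $v$ vanishes near the point of contact on $\partial B_j$.

Insert (4.7) into (4.5), written for $\tilde X$. Given a $\lambda$-smooth test function for $\mathbf N$, solve the adjoint of the linear differential equation for $\mathbf N$ with this source. The solution is $\lambda$-smooth. It has compact support after a bounded multiple of a fixed bump function is subtracted from the source. We obtain
$$|\langle v,\phi\rangle|\le C\lambda^{(d-10)_+}$$
for all $\lambda$-smooth $\phi$ supported in a short interval, first for the normal components and then for the tangential ones. Taking $\phi$ to be a localized exponential shows that $v\in H_{\rm loc}^{-(d-10)_+-1}$.

After finitely many repetitions we reach $d=1$. Now fix $\alpha$ and let $\lambda\to\infty$ in (4.7). This gives $\mathbf E(v)=0$. By (4.5), $v$ is $C^4$ on the arcs $A_i(75^\circ)$, and
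$$|N_i'|+|T_i|\le o(1)\,\mathfrak n\quad\text{on }A_i(70^\circ),\qquad \mathfrak n=\max_i\max_{A_i(70^\circ)}|N_i|.\tag{4.8}$$

### 4.3. A pocket and the end of the proof

Place the tips of $B_i,B_{i+2},B_{i+4},B_{i+6}$ in a rhombus, with four gaps of width $g$, and retract the other fingers. Let the normals of contact make the angle $\phi\in(35^\circ,40^\circ)$ with the axis of $B_i$. For circular tips of radii $a,b$, the area of the enclosed pocket at $g=0$ is
$$(a+b)^2\sin2\phi-2\phi a^2-(\pi-2\phi)b^2 .$$
Its derivative in $\phi$ is bounded below by a positive constant. The same is therefore true for $X$.

Let $\operatorname{Fl}(v)$ be the flux of $v$ into the pocket. The extension of Lemma 4.1, with prescribed fluxes through the gaps, has energy $O(g^{-5/2})$ in general. Its energy is $O(g^{-3/2})$ when the total flux is zero.

The motion $e=\partial_\phi q$ has nonzero flux. This flux must cross every section $|x|\le\sqrt g$ of some gap. So the solution with data $e$, cut off to a neighbourhood of the pocket, has energy $\mathsf E\simeq g^{-5/2}$. The data removed by the cutoff contribute bounded energy. Near the pocket, write $v$ as a multiple of $e$ plus a field with zero flux. The Cauchy–Schwarz inequality gives
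$$\langle\vartheta_\phi,v\rangle=-\frac{\operatorname{Fl}(v)}{\operatorname{Fl}(e)}\,\mathsf E+O(g^{-2}),\qquad\langle\vartheta_g,v\rangle=O(g^{-5/2}).$$
The distributional part of $v$, which is supported away from the pocket, contributes only $O(g^{-5/4})$.

Integrate around a rectangle $I\times[g,g_0]$ and let $g\to0$. The side $I\times\{g\}$ would dominate if $\operatorname{Fl}(v)$ did not vanish on $I$. Hence $\operatorname{Fl}(v)=0$ for every $\phi$.

By (4.8), each $N_i$ equals a constant $\bar N_i$ up to $o(1)\mathfrak n$. So
$$\phi\,a\bar N_i+(\pi/2-\phi)\,b\bar N_{i+2}=o(1)\mathfrak n .$$
Two values of $\phi$ give $\mathfrak n=o(1)\mathfrak n$. Thus $v=0$ on all the arcs $A_i(70^\circ)$.

Now repeat Section 4.2 with (4.6) in place of (4.5). On the whole of $\partial B_i$, the function $N_i$ solves a homogeneous linear differential equation, and $T_i$ is a multiple of $N_i$. Since $N_i$ vanishes on an arc, $v=0$. This proves (4.1) and Proposition 2.1. ∎

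## 5. Propagation of the shape of the fingers

The loops given by Proposition 2.1 depend on the shape and may be very long. The next lemma shows that finitely many suffice, and that their effect on the highest derivative has a universal bound.

Let $\mathcal U$ be a compact set of smooth fields supported in $|y|\le y_1+1$, with $C^5$ norms at most $1+\sup_\sigma\|\partial_\sigma X_\sigma^*\|_{C^5}$.

**Lemma 5.1.** *There is a constant $C_0$, independent of $s$, $\sigma_0$ and $\mathcal U$, with the following property. For every $\delta'>0$ there is a finite family of pairs $(q,c)$ such that, for all $X\in\mathcal K$ and $\mathsf U\in\mathcal U$, one of the pairs keeps the gaps uniformly bounded below and satisfies*
$$|E|\le\delta'\varpi,\qquad[E]_{s,a}\le C_0\varpi(a),\qquad\text{where }E=r^{-1}\Big(\mathcal N_X\oint\vartheta_X+c-\mathsf U\Big).$$

**Proof.** Fix $(X,\mathsf U)$. Solving the Dirichlet problem inside the fingers gives a load $L$ and a constant $c$ with $\mathcal N_XL+c=\mathsf U$. The norm of $L$ in $\mathcal H^3$ is bounded by an absolute constant. By Proposition 2.1, we can choose a loop for which $\oint\vartheta_X$ is as close to $L$ as we wish in $\mathcal H^{s-1/2}$.

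By compactness, it suffices to show that this pair works in a neighbourhood of $(X,\mathsf U)$. Let $X_n\to X$ in $\mathcal K$, and put $V_n=\mathcal N_{X_n}\oint\vartheta_{X_n}$ and $V=\mathcal N_X\oint\vartheta_X$. The pointwise bound follows from the continuity noted in Section 3.1. The $V_n$ are bounded in $\mathcal H^{s+1/2}$ and $r^{\gamma-1}/\varpi\to0$ at infinity, so the second bound holds for large $|a|$. It remains to prove, locally uniformly in $a$, that
$$\limsup_n\,[r^{-1}(V_n-V)]_{s,a}\le C\varpi(a),\tag{5.1}$$
with $C$ absolute.

In the frame of one finger, integrate the exterior velocity and pressure over the loop. This gives a Stokes solution in a thin collar, with zero boundary velocity and with traction $\oint\vartheta_{X_n}$. Flatten the boundary by
$$\Phi_n=X^*_{\sigma_n}+r\,(z\nu^*_{\sigma_n}+\mathsf J_{|z|}Y_n),$$
where $\nu^*_\sigma$ is the normal of $X^*_\sigma$ and $\mathsf J_z$ is mollification at scale $z$. Rescale by $r(a)$. The mollifier commutes with $\partial_y$, so on a small window
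$$\limsup_n\|\partial_y^s\nabla(\Phi_n-\Phi)\|_{L^2}\le C\sup_n[Y_n-Y]_s\le10\,C,$$
with $C$ absolute.

Apply (3.2) to $\partial_y^s$ of the difference of the integrated solutions. The lower-order commutators and the cutoff terms tend to zero by compact embedding. The only remaining source is bounded by $C|\bar U|\,|\partial_y^s\nabla(\Phi_n-\Phi)|$, where $\bar U$ is the integrated velocity gradient and pressure for $X$.

On the boundary, $\bar U$ is determined by the traction, because the velocity vanishes. So $|\bar U|\le Cr^{\gamma-1}$ there, with $C$ absolute. We choose the cutoff so thin that the same bound holds on its support. This affects only the terms which tend to zero.

We conclude that $\partial_y^s$ of the difference of the exterior stresses has local $L^2$ norm at most $C\varpi(a)$ in the limit. This bounds the difference of the loads. Apply (3.2) once more, inside the finger, where the velocity gradient and pressure are also $O(r^{\gamma-1})$. Taking the trace proves (5.1). ∎

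**Proof of Proposition 2.2.** Take $\sigma_0=\min(1,1/(2C_0))$. Let $0\le\zeta\le1$ equal $1$ for $|y|\le y_1$ and vanish for $|y|\ge y_1+1$. Let $\mathsf J$ be a mollifier with $|\mathsf JY-Y|\le\delta'$ on $\mathcal B$. Write $Y^0=Y(0)$. At each integer time, select the pair of Lemma 5.1 for the current shape and the field
$$\mathsf U=\partial_\sigma X_\sigma^*-\sigma_0^{-1}\zeta r\,\mathsf JY^0 .$$
These fields form an admissible set $\mathcal U$ when $\delta$ is small.

By (2.2), (3.1) and the Lipschitz dependence on the shape, one loop changes $X$ by
$$K^{-1}\Big(\mathcal N_X\oint\vartheta_X+c\Big)+O(K^{-2})\quad\text{in }\mathcal H^{s+1/2}.$$
The change during the loop is $O(K^{-1})$. Summing, we obtain for large $K$
$$Y=Y^0-\frac\sigma{\sigma_0}\zeta\,\mathsf JY^0+E',\qquad|E'|\le2\delta'\varpi,\qquad[E']_{s,a}\le\varpi(a).\tag{5.2}$$
Since $[\zeta\mathsf JY^0]_s\le1+o(1)$, the shape stays strictly inside $\mathcal K$, so the selection can be continued. Interpolation in (5.2) gives the second assertion of (2.3).

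The rescaled shape is given by
$$Y^{\rm new}\circ\varphi=e^{\sigma_0}\frac r{r\circ\varphi}\,Y(T_*),$$
and the factor equals $1$ for $|y|\ge y_1$. In that region $\varpi\circ\varphi\le(1-c)\varpi$. In the other region $|Y(T_*)|\le C\delta'$. Hence $|Y^{\rm new}|\le\delta(2-\varpi)$ if $\delta'\ll\delta$.

Finally, $\varphi'\ge1+c\varpi$, and all derivatives of $\varphi'$ are $O(\varpi)$. Also $[Y(T_*)]_{s,a}\le1+C\varpi(a)$ by (5.2). The change of variable alters the cutoff and the $H^{1/2}$ norm by $O(\varpi(a))$. The chain rule gives
$$[Y^{\rm new}]_{s,\varphi(a)}\le\frac{1+C\varpi(a)}{(1+c\varpi(a))^s}+o(1)\varpi(a),\tag{5.3}$$
with $c,C$ independent of $s$. For $s$ large, the fraction is at most $1-\varpi(a)/2$. We then take $\delta$ small, then $\delta'$, then the loops, and finally $K_0$. ∎

## 6. Propagation of the striated regularity of the layer

This section proves Proposition 2.3. We fix $\delta$ so small that the $o(1)$ terms below are negligible. This fixes $K_0$. We then fix $\mu$. The remaining parameters are a large integer $k\ge s+6$, a large $M$ and a small $w$, chosen in this order. The letter $G$ denotes constants independent of these three.

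### 6.1. The class $\mathcal S$

Near each finger, use the coordinates $\Psi(y,z)=X^*(y)+zr(y)\nu^*(y)$, $|z|\le3z_0$. Let $\mathcal J=|\det\nabla\Psi|$. For $|y|\ge y_1$,
$$e^{\sigma_0}\Psi(y,z)=\Psi(\varphi(y),z).\tag{6.1}$$
Fix a smooth monotone function $\bar\rho(b)$, equal to $\rho_2$ for $b\le-1/2$ and to $\rho_1$ for $b\ge1/2$.

A smooth even density with bounded derivatives belongs to $\mathcal S$ if it has the following form. Near each finger it equals $\bar\rho(b)$ on a curve $z=\eta(y,b)$, for $|b|\le1$. It equals $\rho_2$ on the inner side of these layers and $\rho_1$ on the outer side. The function $\eta$ is smooth, $\partial_b\eta=e^\theta$, and:

- **(S1)** the curves $b=0$ are the images of a shape in $\mathcal B$;
- **(S2)** $\theta\le\log w-A_0\varpi(\max(|y|,y_2))$;
- **(S3)** $|\partial_y^j\theta|\le A_j$ for $j=1,2,3$;
- **(S4)** for all $a$, the quantities $[\eta(\cdot,\pm1)]_{k,a}$, and the norms in $L^2(e^\theta dy\,db)$ of $\chi(y-a)\partial_y^{k+1}\eta$ and $\chi(y-a)\partial_y^k\theta$, are at most $M$.

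The absolute constants $y_2,A_0,\dots,A_3$ are chosen in Section 6.4. The choice $\eta=we^{-A_0}b$ gives the distinguished member of $\mathcal S$.

We need charts in which the viscosity depends on one variable. For $|y-a|<4$, label the curves of the layer by $z=\eta(a,b)-\eta(a,0)\in[z_-,z_+]$. Extend $\eta$ to $|z|<z_0$ by
$$z-z_\pm+\mathsf J_{|z-z_\pm|}\eta(\cdot,\pm1).$$
Composing with $\Psi/r(a)$ gives a chart $\Phi^0$.

By (S1)–(S3), for $w$ small this chart is uniformly bi-Lipschitz, and $|\partial_y^j\nabla\Phi^0|\le C$ for $j\le2$. By (S4) and interpolation, there is $c_k>0$ such that
$$\|\partial_y^k\nabla\Phi^0\|_{L^2}\le CM+C_kM^{1-c_k},\qquad|\nabla\Phi^0|_{k-1}\le C_kM^{1-c_k}.\tag{6.2}$$
Overlapping charts have the same vector field $\partial_y$.

Cover the rest of the plane by balls of radius comparable to $\langle x\rangle$ which avoid the layers. On these balls, after rescaling, we use all derivatives in place of $\partial_y$. The charts above are smooth, with bounds independent of $M$, where they meet these balls.

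Let $\mathcal X$ be the algebra whose norm is the supremum of $|\cdot|_{k,Q}$ over all these windows. Let $\mathcal Z$ be the corresponding space of pairs $(v,p)$. Its norm is the $\ell^2$ sum of the rescaled local norms of $(v,\nabla v,p)$, multiplied by $\langle x\rangle^{1-\gamma}$. In particular, the rescaled local norms of an element of $\mathcal Z$ are $O(\varpi)$.

### 6.2. The equation in Lagrangian variables

Let $\Phi(t)$ be the flow map, read in these charts. The image of the curve $b=0$ carries the parametrization given by (S1), and we write it as $X+q$. We choose $q(t)$ and $e(t)$ as in Proposition 2.2.

We argue by continuity under three assumptions:

- the conclusions of Proposition 2.2 on $X$ and the gaps hold up to the current time;
- the bi-Lipschitz constant of $\Phi$, and $|\partial_y^j\nabla\Phi|$ for $j\le2$, are at most $2G_1$;
- $\|\nabla\Phi\|_{\mathcal X}\le2M_1$.

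Let $m$ be the true viscosity. Let $m^\sharp$ be the viscosity equal to $K$ and $1$ on the two sides of $b=0$. By Section 3.1 and (3.3), the Stokes problem for $m^\sharp$, with normalization (2.1), is well posed in $\mathcal Z$.

The two viscosities differ on a set of relative area $O(w)$. For any convex combination of them, a solution in $\mathcal Z$ therefore satisfies
$$\|(v,p)\|_{\mathcal Z}\le C\big(\|(v,p)\|_\gamma+\text{data}\big),\qquad \|(v,p)\|_\gamma\le C\big(w^{1/2}\|(v,p)\|_{\mathcal Z}+\text{data}\big).$$
For $w$ small, the method of continuity shows that the problem for $m$ is well posed in $\mathcal Z$. Let $V(t,\Phi)$ be its Lagrangian velocity with data $e(t)$. Since $\mathcal X$ is an algebra, $V$ is a smooth vector field near our maps $\Phi$, with bounds on all its derivatives.

Let $\mathsf G(t,\Phi)\mathsf A$ be the velocity produced by the body force $-R^{-2}\chi(\Phi/R)\rho\,\mathsf A$, with $e=0$. Because $R^{-2}\chi(x/R)\langle x\rangle^2\le5$, the operator $\mathsf G$ and its derivatives are bounded uniformly in $R$. Define
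$$V_0=V,\qquad V_{j+1}=V+\varepsilon\,\mathsf G\,\mathcal D_jV_j,\qquad\mathcal D_j=\partial_t+V_j\cdot\partial_\Phi .$$
By induction, $V_{j+1}-V_j=O_j(\varepsilon^{j+1})$, together with all derivatives.

We solve the ordinary differential equation $\dot\Phi=V_J(t,\Phi)$. Its acceleration is $\mathcal D_JV_J$, so it yields (2.4) with
$$F\circ\Phi=\varepsilon R^{-2}\chi(\Phi/R)\rho\,(\mathcal D_JV_J-\mathcal D_{J-1}V_{J-1})=O_J(\varepsilon^{J+1}).\tag{6.3}$$
All these fields vanish near integer times. Below, $o_w(1)$ denotes a quantity which tends to zero with $w$ when $k,M,G_1,M_1$ are fixed. We take $C_J$ so large that $V_J-V=o_w(1)$ in $\mathcal Z$.

### 6.3. Estimates during one step

Let $u^\sharp$ be the Eulerian solution for $m^\sharp$. By Section 3.1, its rescaled piecewise $C^4$ norms are at most $G\varpi$, with $G$ independent of $G_1$ and $M_1$.

The solutions for $m$ and $m^\sharp$ are bounded in $\mathcal Z$, and they differ by $O(w^{1/2})$ in $\|\cdot\|_\gamma$. By interpolation, their $y$-derivatives of order less than $k$ are close in $L^2$. The $z$-derivatives of the good components are bounded. Hence, in the weighted sense,
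$$v-v^\sharp=o_w(1),\qquad\partial_y^j(\mathcal G-\mathcal G^\sharp)=o_w(1)\quad\text{uniformly, for }j\le k-3.\tag{6.4}$$
In particular, the central curve satisfies (2.2) when $w$ is small. So Proposition 2.2 applies to it.

Each curve $z=\text{const}$ stays on one side of the central curve. By (6.4), it moves with the field $u^\sharp$ up to $o_w(1)$ in $C^3_y$. Thus $\partial_y\Phi$ is bounded in $C_y^2$, and bounded below, by a constant independent of $G_1$ and $M_1$.

The Eulerian quantities $(\nabla u,p)\circ\Phi$ are smooth functions of $m$, $\partial_y\Phi$ and $\mathcal G$ alone. By (6.4), their $C_y^2$ norms are at most $G\varpi$. Integrating $\partial_t\nabla\Phi=(\nabla u\circ\Phi)\nabla\Phi$ recovers the low-order assumptions with a constant $G_1$ independent of $k,M,w$. On the balls away from the layers, interior regularity gives the same conclusion. We also obtain the velocity bound in (2.5).

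Estimate (3.3) is linear in $|\nabla\Phi|_j$. Gronwall's inequality therefore bounds the supremum over windows of $|\nabla\Phi(t)|_j$ by a constant times its initial value, for $j\le k$. This fixes $M_1$ and closes the continuity argument.

Finally, apply (3.4) with $A=G\varpi(a)$, and use (6.2) and Gronwall's inequality. On a window centred at $a$ we obtain
$$\|\zeta\partial_y^k\nabla(\Phi(T_*)-\Phi(0))\|_{L^2}\le\varpi(a)\big(GM+C_kM^{1-c_k}\big).\tag{6.5}$$
The lower-order norms of this increment are at most $C_k\varpi(a)M^{1-c_k}$.

### 6.4. Return to the class $\mathcal S$

Let $(\Upsilon,H)(y,b)$ be the $\Psi$-coordinates of $e^{\sigma_0}$ times the final position of the particle $(y,b)$. The new layer is defined by
$$\eta^{\rm new}(\Upsilon(y,b),b)=H(y,b).$$
Condition (S1) follows from (2.3).

By (2.3) and (6.1), we have $\Upsilon=\varphi+o(1)\varpi$ in $C_y^4$ on the central curve. By the bounds on $\partial_z\partial_y^j\Phi$ and the thinness of the layer, this holds on all its curves, up to $o_w(1)\varpi$. In particular, $\partial_y\Upsilon\ge1+c\varpi$.

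Conservation of area gives
$$\theta^{\rm new}(\Upsilon,b)=\theta+\Delta,\qquad\Delta=2\sigma_0-\log\partial_y\Upsilon+\log\mathcal J(y,\eta)-\log\mathcal J(\Upsilon,H).\tag{6.6}$$
For the ideal motion, $\Delta$ vanishes for $|y|\ge y_1$. At $y=0$ it equals $(2-\beta'(0))\sigma_0<0$. This is the thinning of the layer. Consequently, there is an absolute $y_2>0$ such that
$$\Delta\le0\ \text{ for }|y|\le y_2,\qquad |\Upsilon|\ge|y|+c\ \text{ for }|y|\ge y_2,\qquad|\partial_y^j\Delta|\le C\varpi\ \text{ for }j\le3.$$
So (S2) is preserved if $A_0$ is large.

Differentiating (6.6) gives
$$|\partial_y^j\theta^{\rm new}|\circ\Upsilon\le\frac{A_j+C(A_1,\dots,A_{j-1})\varpi}{1+c\varpi}.$$
Choosing $A_1,A_2,A_3$ successively large preserves (S3).

For (S4), let $h$ be one of $\eta(\cdot,\pm1)$, $\eta$, $\theta$. Let $n$ be the number of $y$-derivatives of $h$ appearing in (S4), and put $\hat h=h^{\rm new}\circ\Upsilon$. By (6.1), (6.5), (6.6) and the trace theorem, the top-order norms of $\hat h-h$ and $\Upsilon-\varphi$ are bounded by the right side of (6.5). The chain rule reads
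$$(\partial_y^nh^{\rm new})\circ\Upsilon=(\partial_y\Upsilon)^{-n}\Big(\partial_y^n\hat h-(\partial_yh^{\rm new}\circ\Upsilon)\,\partial_y^n\Upsilon\Big)+\cdots .$$
Each omitted term has lower order and contains a derivative of $\Upsilon$ of order at least two. By the Gagliardo–Nirenberg inequality, these terms contribute at most $C_k\varpi M^{1-c_k}$. The measure and the cutoff change by $O(\varpi)$.

As in (5.3), each quantity in (S4) centred at $\varphi(a)$ is therefore at most
$$\frac{1+G\varpi(a)}{(1+c\varpi(a))^k}\,M+C_k\varpi(a)M^{1-c_k}.$$
Choose $k$ so that the fraction is at most $1-\varpi(a)/2$. Then choose $M$ large and $w$ small. This preserves (S4).

### 6.5. Estimates of all derivatives

The construction of $V_j$ commutes with a change of Lagrangian labels. To estimate it at a given time, we may thus take $\Phi$ to be the identity and carry the norms of $\mathcal X$ and $\mathcal Z$ along the flow.

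Assume the hypothesis of (2.6). Add to these norms the $C^{m-1,1/2}$ norms on the balls $B(x,\mathfrak h(x))$, rescaled to unit size. For $\mathcal Z$, we apply them to $(\nabla v,p)$ with the same weight as before. The result is again an algebra and a module over it, and $\rho$ and $\mu(\rho)$ are bounded in the algebra.

We already control $(\nabla u,p)$ in $L^\infty$. The interior Schauder estimate on these balls then shows that the Stokes solution operator is bounded in the enlarged norm, uniformly in $\mathfrak h$. So the estimates of Section 6.2, including (6.3), hold in this norm, with constants depending on $J$ and $m$.

Material derivatives are powers of $\mathcal D_J$. If we enlarge $C_J$, then (2.6) follows for $m\le J$ with constants independent of $J$. For given $m$, the finitely many values $J<m$ are absorbed into $C_m'$.

It remains to check smoothness. The ordinary differential equation is locally solvable in each enlarged space. Its solution persists, because (2.6) and the transport equation propagate $|\nabla^j\rho|\le\mathfrak h^{-j}$ with $\mathfrak h=c\,e^{-Ct}$. Hence the solution is smooth, and $\rho(T_*)$ has bounded derivatives. Proposition 2.3 is proved. ∎

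## Appendix. Proof of Lemma 4.2

Fix a gap in $[g,4g]$ and a value $\xi_0$. We estimate derivatives in $\xi$ at $\xi_0$. The notation $g^{-\mathsf a}$ stands for a power which is independent of $s$ and of the number of derivatives.

**The mollified shape.** Use the coordinates $(x,Z)$ of Lemma 4.1, attached to the contact at $\xi$. Let $\Xi_\xi$ map the exterior domain at $\xi_0$ to that at $\xi$, and preserve $(x,Z)$ in the gaps. Outside the zones where $\tilde X$ is smooth, we take it to be a translation near each finger. The ratio $h(x,\xi)/h(x,\xi_0)$ has the same bounds as a smooth function of $x^2/(g+x^2)$ and $x$. So in the gaps
$$|\partial_\xi^j\nabla\Xi_\xi|+h\,|\partial_\xi^j\nabla^2\Xi_\xi|\le C_j\lambda^j .$$
The corresponding scale-invariant bounds hold elsewhere.

Use the Piola transform, which makes the constraint $\operatorname{div}u=0$ independent of $\xi$. Fields vanishing on the walls satisfy $\|u/h\|_{L^2}\le C\|\nabla u\|_{L^2}$ in the gaps. Hence the $j$-th derivative of the transformed bilinear form has norm $O(\lambda^j)$, uniformly in $g$. By Lemma 3.1, the same is true of its inverse.

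Lifting the boundary data, removing a divergence and recovering the pressure each cost a factor $g^{-\mathsf a}$, and each is done only once. The full solution operator $\mathsf S_\xi$, and the solution $\tilde U=(\nabla v,p)$ for the translation data, therefore satisfy
$$\|\partial_\xi^j\mathsf S_\xi\|+\|\partial_\xi^j\tilde U\|\le C_jg^{-\mathsf a}\lambda^j\tag{A.1}$$
in the weighted $L^2$ norms.

**The true shape.** On the reference boundary, let $d_\xi$ be the displacement $X-\tilde X$ at the image point under $\Xi_\xi$. We have $\|X-\tilde X\|_{H^{j+1/2}}\le C\lambda^{j-s}$ for $j\le s$. So
$$\|\partial_\xi^jd_\xi\|_{H^{l+1/2}}\le C\lambda^{j+l-s},\qquad l\le2,\quad j+l\le s .$$
Extend $d_\xi$ by a fixed operator of norm $g^{-\mathsf a}$, and add it to $\Xi_\xi$. This parametrizes the true domain. The coefficients of the system change by a compactly supported term $\mathsf P$ with
$$\|\partial_\xi^j\mathsf P\|_{L^\infty}\le Cg^{-\mathsf a}\lambda^{j+2-s}\quad(j\le s-2),\qquad\|\partial_\xi^j\mathsf P\|_{L^2}\le Cg^{-\mathsf a}\lambda^{j+2-s}\quad(j\le s).$$
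The true solution satisfies $U=\tilde U+\mathsf S_\xi\mathsf PU$.

Elliptic regularity of a fixed order bounds $U$ and $\partial_\xi U$ in $L^\infty$ by $Cg^{-\mathsf a}$. We use this bound when $s-1$ or $s$ derivatives fall on $\mathsf P$. For $s$ large, $g^{-\mathsf a}\lambda^{2-s}$ is small. Leibniz' formula, (A.1) and induction on $j$ give
$$\|\partial_\xi^j(U-\tilde U)\|\le Cg^{-\mathsf a}\lambda^{j+2-s},\qquad j\le s.\tag{A.2}$$

**Integration along the contact.** By the weak formulation, (A.1) and (A.2) hold for the pulled-back loads in $H^{-1/2}$, with one more factor $g^{-\mathsf a}$. In terms of the parameter $y$ of a finger, differentiation at fixed $x$ is the vector field
$$\mathsf D=\partial_\xi+b\,\partial_y ,$$
where $b$ is $\lambda$-smooth. At the contact, $b$ is the velocity of the point of contact along that finger. It equals $1$ on $B_i$, and it is a nonzero multiple of $\kappa_i/\kappa_j$ on $B_j$. Under the hypothesis of the lemma, $b$ does not vanish on the support of $\zeta$, provided this support is small.

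Write $\partial_y=b^{-1}(\mathsf D-\partial_\xi)$ in the definition of $\mathcal L_g\alpha$, and integrate by parts in $\xi$. Each of the $m$ derivatives in $y$ either becomes a derivative $\mathsf D$ of the load or falls on a $\lambda$-smooth coefficient. In both cases it costs a factor $\lambda$. The term $\partial_\xi\alpha$ costs one more. The two estimates of the lemma now follow from (A.1) and (A.2). ∎
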